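\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[centering,width=15.1cm,height=22.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\ee}{{\mathrm e}}

\title{Node Polynomials by Lagrange Inversion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
F.~Block determined the node polynomials $N_\delta(d)$ of the plane for
$\delta\le14$ by a computer enumeration of templates, and showed that they
count $\delta$-nodal curves of degree $d$ whenever $d\ge\delta$. We reprove
both results by applying Lagrange inversion to floor diagrams. The threshold
then takes less than a page. The enumeration is replaced by closed formulas
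for the two unidentified series in the G\"ottsche--Yau--Zaslow formula. These
give every node polynomial, and for $\delta\le14$ they can be expanded by hand.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

\subsection*{Node Polynomials}

A general pencil of plane curves of degree $d$ has $3(d-1)^2$ singular
members. This is the first case of the \emph{Severi degree} $N^{d,\delta}$,
the number of $\delta$-nodal curves of degree $d$, reducible ones included,
through $\frac{d(d+3)}2-\delta$ general points of $\PP^2$. By a theorem of
S.~Fomin and G.~Mikhalkin \cite{FM}, it agrees for large $d$ with a
polynomial $N_\delta(d)$, the \emph{node polynomial}. We record these
polynomials through their logarithm:
\[
\log\sum_{\delta\ge0}N_\delta(d)x^\delta=\sum_{\delta\ge1}Q_\delta(d)x^\delta .
\]
They were found for $\delta\le8$ by S.~Kleiman and R.~Piene \cite{KP}, and
for $\delta\le14$ by F.~Block \cite{Bl}.

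Let $D=q\frac{d}{dq}$, and put
\[
\phi=\prod_{n\ge1}(1-q^n),\qquad
g=-D\log\phi=\sum_{l,w\ge1}wq^{lw},\qquad
x=Dg=\sum_{l,w\ge1}lw^2q^{lw}.
\]
The \emph{G\"ottsche--Yau--Zaslow formula}, conjectured in \cite{Go} and
proved by Y.-J.~Tzeng \cite[Theorems 1.1 and 1.2]{Tz}, states that there are
$B_1,B_2\in1+q\QQ[[q]]$ with the following property. If a line bundle $L$ on
a smooth projective surface with canonical class $K$ is $(5\delta-1)$-very
ample, then the number of $\delta$-nodal curves in $|L|$ through
$\dim|L|-\delta$ general points is the coefficient of $x^\delta$ in
\begin{equation}\label{eq:GYZ}
(x/q)^{\chi(L)}\,B_1^{K^2}\,B_2^{LK}\,\big(\phi^{24}Dx/q\big)^{-\chi(\mathcal O)/2}.
\end{equation}
That theorem does not say what $B_1$ and $B_2$ are, and finding them is
equivalent to finding the node polynomials. Identifying them is the first
problem in Kleiman's list \cite{Kl}, and the recent survey \cite{BD} still
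calls them unknown.

\subsection*{Main Results}

Our main purpose is a short proof of Block's theorem
\cite[Theorems 1.1 and 3.1]{Bl}.

\begin{theorem}\label{thm:table}
For $\delta\le14$, the polynomial $\delta\,Q_\delta(d)$ has the following
coefficients.
{\small
\[
\begin{array}{r|r|r|r}
\delta&d^2&d&1\\ \hline
1&3&-6&3\\
2&-42&117&-75\\
3&690&-2364&1899\\
4&-12060&47835&-45207\\
5&217728&-965646&1031823\\
6&-4010328&19451628&-22907925\\
7&74884932&-391230216&499072374\\
8&-1412380980&7860785643&-10727554959\\
9&26842726680&-157836614730&228307435911\\
10&-513240952752&3167809665372&-4822190211285\\
11&9861407170992&-63560584231524&101248067530602\\
12&-190244562607008&1275088266948600&-2115732543025293\\
13&3682665360521280&-25576895657724768&44039919476860362\\
14&-71494333556133600&513017995615177680&-913759995239314452
\end{array}
\]}
\end{theorem}

We read it off from a formula valid for all $\delta$, which appears to be
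new. Square brackets denote coefficient extraction. Let $b_i=D\log B_i$ and
\[
S=\sum_{l,w\ge1}w^3q^{lw-1}\sum_{|i|<l}(l-|i|)\,\xi^i
 =1+(\xi+10+\xi^{-1})q+\cdots .
\]

\begin{theorem}\label{thm:closed}
The series $B_2$ and $B_1$ are determined by
\begin{gather}
\log B_2=\tfrac12\,[\xi^0]\log S,\label{eq:B2}\\
8b_1+(2b_2+1)^2=D^2x/Dx.\label{eq:B1}
\end{gather}
Consequently, for every $\delta\ge1$,
\begin{equation}\label{eq:Q}
\delta\,Q_\delta(d)=[q^0]\;x^{-\delta}\Big(\frac58\,\frac{D^2x}{Dx}+12g-\frac12
-\frac12\big(d+\tfrac32+3b_2\big)^2\Big).
\end{equation}
\end{theorem}

We also recover the other two theorems stated in the introduction of
\cite{Bl}. The next one gives the ten leading coefficients of $N_\delta(d)$,
of which \cite[Theorem 1.2]{Bl} displays nine in expanded form.

\begin{theorem}\label{thm:coeffs}
Define polynomials $\Pi_k(d)$ by
$\sum_k\Pi_kx^k=\exp\sum_{j\ge2}Q_jx^j$, so that $\Pi_0,\dots,\Pi_8$ are
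given by Theorem~\ref{thm:table}. For every $\delta$,
\[
N_\delta(d)=\frac{3^\delta}{\delta!}\sum_{k=0}^{8}
\frac{\delta(\delta-1)\cdots(\delta-k+1)}{3^k}\,(d-1)^{2\delta-2k}\,\Pi_k(d)
+O(d^{2\delta-10}).
\]
\end{theorem}

The last is the polynomiality threshold \cite[Theorem 1.3]{Bl}.

\begin{theorem}\label{thm:threshold}
If $d\ge\delta\ge1$, then $N^{d,\delta}=N_\delta(d)$.
\end{theorem}

Two geometric results are taken as given: the floor diagram count
(Theorem~\ref{thm:floor}), on which \cite{Bl} also rests, and formula
\eqref{eq:GYZ}, which the proofs in \cite{Bl} do not need. Our proof of
Theorem~\ref{thm:threshold} uses only the former. It shows on the way that
$N_\delta$ exists and that $\deg Q_\delta\le2$.

Section~\ref{sec:floor} contains the inversion lemma behind all the proofs.
Theorems~\ref{thm:closed} and~\ref{thm:table} are proved in
Section~\ref{sec:closed}, Theorem~\ref{thm:threshold} independently in
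Section~\ref{sec:threshold}, and Theorem~\ref{thm:coeffs} in
Section~\ref{sec:coeffs}.

\subsection*{Earlier Approaches: Enumeration and Recursion}

Block's proof of Theorem~\ref{thm:table} runs through more than $10^8$
templates and took about $70$ days of computer time. The shortest earlier
route known to us is G\"ottsche's \cite{Go}. It combines \eqref{eq:GYZ}, the
threshold $d\ge\lceil\delta/2\rceil+1$ later proved by Kleiman and V.~Shende
\cite{KS}, and a computer run of the Caporaso--Harris recursion \cite{CH}. We
keep the first ingredient and need neither of the others. No Severi degree
has to be computed and no graphs have to be listed. F.~Liu and B.~Osserman
\cite{LO} also have formulas for $B_1$ and $B_2$, but as sums over all
templates.

Theorem~\ref{thm:threshold} has been proved by iterated summation over
templates \cite{Bl}, through Hilbert schemes \cite{KST}, and from a linearity
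theorem of Liu \cite[Theorem 2.12]{Li}; see also \cite{BCK}. The proof of
that linearity theorem occupies four sections of \cite{Li}. Here a single
residue computation, Lemma~\ref{lem:inversion}, takes its place. We do not
reprove the sharper thresholds of \cite[Proposition 1.4]{Bl} and \cite{KS}.

\subsection*{Sources of the Method}

Passing to logarithms and connected graphs is due to \cite{BCK,Li}, and
Lemma~\ref{lem:reach} is a variant of inequalities in \cite[Section 4]{Bl}
and \cite[Section 4]{LO}. Lemma~\ref{lem:inversion} is an instance of
I.~J.~Good's multivariate Lagrange inversion \cite{Gd}. Corners of polygons,
and the partition function they produce, were studied in \cite{LO,GK}. The
proof of \eqref{eq:B2} is a formal version of Szeg\H{o}'s limit theorem. A
constant term formula of similar shape, for Verlinde series of Hilbert
schemes, appears in \cite{GM}. Equation \eqref{eq:locus} below is a locus
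equation in the sense of Airault, McKean and Moser \cite{AMM}, and
Lemma~\ref{lem:ode} uses the third order operator of KdV theory together with
its first integral \cite{GD}.

\section{Floor Diagrams and Lagrange Inversion}\label{sec:floor}

We describe the marked floor diagrams of E.~Brugall\'e and Mikhalkin
\cite{BM} as lists of words. The floors are $1,\dots,n$, and floor $a$
separates \emph{gap} $a-1$ from gap $a$.

\begin{definition}
An \emph{elevator} $e=(I,w,j)$ consists of a finite interval $I\subset\ZZ$ of
gaps, which it \emph{covers}, a weight $w\ge1$, and a marked gap $j\in I$.
Its \emph{cogenus} is $\delta(e)=w|I|-1$, and it is \emph{long} if
$\delta(e)>0$. Let $E_n$ be the set of elevators with $I\subset[0,n]$ that
have weight $1$ if they cover $0$ or $n$.

A \emph{marked floor diagram} assigns to each $j\in[0,n]$ a word whose
letters are elevators in $E_n$ marked at $j$. Its \emph{width} $\beta_j$ is
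the total weight of all letters, in all the words, that cover $j$. We write
$Z_\beta$ for the sum of $\prod_{\text{letters}}w^2x^{\delta(e)}$ over all
diagrams with widths $\beta=(\beta_0,\dots,\beta_n)$.
\end{definition}

In the usual picture, an elevator with $I=[a,c-1]$ is an edge from floor $a$
to floor $c$, unbounded if $a=0$ or $c=n+1$. The $j$th word lists, in order,
the edges whose marked points lie in gap $j$. The following theorem is stated
in this generating function form in \cite[Section 2]{Li} and
\cite[Sections 2 and 3]{LO}.

\begin{theorem}[{\cite{BM}, \cite[Corollary 1.9]{FM}, \cite[Proposition 3.3]{AB}}]
\label{thm:floor}
\leavevmode
\begin{enumerate}
\item For $d\ge1$ we have $\sum_\delta N^{d,\delta}x^\delta=Z_{(0,1,\dots,d)}$.
\item Remove a corner triangle with legs of length $k\ge0$ from a $p\times n$
rectangle. If all sides of the resulting polygon are long compared with
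$\delta$, then the number of $\delta$-nodal curves on the corresponding
polarized toric surface is
\[
[x^\delta]\sum_{A\subset\{1,\dots,n\},\ |A|=k}
x^{\sum_{a\in A}a-\binom{k+1}2}\,Z_{\beta(A)},
\qquad \beta_j(A)=p-\#\{a\in A:a>j\}.
\]
\end{enumerate}
\end{theorem}

Replace the factor $w^2x^{\delta(e)}$ of each long elevator by an
indeterminate $y_e$. Words are counted by geometric series, so with
$z_I=\prod_{i\in I}z_i$ we have
\begin{equation}\label{eq:Z}
Z_\beta=[z^\beta]\prod_{j=0}^n\frac1{1-F_j},\qquad
F_j=z_j+\sum_{e=(I,w,j)\text{ long}}y_e\,z_I^{\,w}.
\end{equation}
The system $F_0=\dots=F_n=1$ has a unique solution $z=\zeta$ in power series
in the $y_e$ with constant term $1$, obtained by iteration. Let $M$ be the
matrix $(z_j\,\partial F_i/\partial z_j)$ at $z=\zeta$.

Monomials $y^G$ correspond to finite multisets $G$ of long elevators. Let
$\nu_j(G)$ be the number of members marked at $j$, and let $\kappa_j(G)$ be
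the total weight of the members covering $j$, minus $\nu_j(G)$. The
$\kappa_j(G)$ are nonnegative and additive in $G$, and their sum is
$\delta(G)=\sum_{e\in G}\delta(e)$. We call $G$ \emph{connected} if it cannot
be split into two nonempty parts covering disjoint sets of gaps.

\begin{lemma}\label{lem:inversion}
If $\kappa_j(G)\le\beta_j$ for all $j$, then
\[
[y^G]\log Z_\beta=-[y^G]\sum_j\big(\beta_j\log\zeta_j+(\log M)_{jj}\big).
\]
\end{lemma}

\begin{proof}
Set $y_e=0$ for $e\notin G$, and let the other $y_e$ be small complex
numbers. In the form $\omega=\prod_jz_j^{-\beta_j-1}(1-F_j)^{-1}dz_j$, the
coefficient of $y^G$ is a constant times
\[
\prod_j\frac{z_j^{\kappa_j+\nu_j-\beta_j-1}}{(1-z_j)^{\nu_j+1}}\,dz_j .
\]
Since $\kappa_j\le\beta_j$, no factor has a pole at infinity. So the residue
of each factor at $0$ is minus its residue at $1$. The residues at $0$ give
$[y^G]Z_\beta$, by \eqref{eq:Z}. The residues at $1$ come from integrating
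$\omega$ over the torus $|z_j-1|=\frac12$. By Cauchy's formula in the
coordinates $F_j$, they give $[y^G]\,\zeta^{-\beta}/\det M$, signs included.
Thus $Z_\beta$ and $\zeta^{-\beta}/\det M$ have the same coefficient of
$y^G$. The same holds for every monomial dividing $y^G$, so we may take
logarithms.
\end{proof}

\section{Closed Formulas for Node Polynomials}\label{sec:closed}

In this section $y_e=w^2x^{\delta(e)}$ and $x=Dg$. In terms of $u_j=x\zeta_j$
the equations $F_j=1$ read
\begin{equation}\label{eq:u}
\sum_{(I,w)\,:\,(I,w,j)\in E_n}w^2u_I^{\,w}=x\qquad(0\le j\le n).
\end{equation}

The solution is local. Iteration shows that each nonconstant monomial $y^G$
in $\zeta_j$ has $G$ connected and covering $j$. In $M_{ij}$ it is connected
and covers both $i$ and $j$, so in $(\log M)_{jj}$ it is again connected and
covers $j$. Such a $G$ stays within distance $\delta(G)$ of $j$. Therefore,
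modulo $q^{m+1}$, \emph{the series $\zeta_j$ and $(\log M)_{jj}$ depend only
on which elevators inside $[j-m,j+m]$ are allowed.}

For $m<j<n-m$ we may thus compute them, modulo $q^{m+1}$, with all elevators
on $\ZZ$ allowed. A gap lies in $l$ intervals of length $l$, so \eqref{eq:u}
is then solved by $u_j=q$, by the definition of $x$. Two gaps at distance
$i<l$ lie in $l-i$ such intervals, so $M$ becomes the matrix of
multiplication by $qS/x$ on Laurent polynomials in $\xi$. Hence
\begin{equation}\label{eq:bulk}
\zeta_j\equiv q/x,\qquad(\log M)_{jj}\equiv[\xi^0]\log(qS/x)
\pmod{q^{m+1}}\qquad(m<j<n-m).
\end{equation}

\subsection*{Adding a Floor}

\begin{proof}[Proof of \eqref{eq:B2}]
Work modulo $q^{m+1}$, and take $k=0$ and $n,p\gg m$ in
Theorem~\ref{thm:floor}(2). Lemma~\ref{lem:inversion} applies to every $G$
with $\delta(G)\le m$. By locality, raising $n$ by one adds one term of the
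kind \eqref{eq:bulk} to the sum in that lemma. So it multiplies the
generating function by $(x/q)^{p+1}\exp(-[\xi^0]\log S)$. On the other hand,
$\chi(L)=(n+1)(p+1)$ and $LK=-2n-2p$, so by \eqref{eq:GYZ} this factor is
$(x/q)^{p+1}B_2^{-2}$.
\end{proof}

\subsection*{Cutting a Corner}

By locality each $u_j$ has a $q$-adic limit as $n\to\infty$, which we again
call $u_j$. By \eqref{eq:bulk}, $u_j\to q$ as $j\to\infty$. For $a\ge1$ put
\[
t_a=u_0u_1\cdots u_{a-1}=q^a(1+O(q)),\qquad v_a=D\log t_a=a+O(q).
\]
Below, $o(1)$ denotes a series that tends to $0$ $q$-adically.

\begin{lemma}\label{lem:corner}
As $k\to\infty$, we have
$v_1+\dots+v_k=\binom{k+1}2+kb_2-b_1-g+o(1)$. In particular,
$v_k=k+b_2+o(1)$.
\end{lemma}

\begin{proof}
Work modulo $q^{m+1}$ with $n,p\gg k\gg m$. By Theorem~\ref{thm:floor}(2) and
Lemma~\ref{lem:inversion}, removing the corner multiplies the generating
function of the rectangle by
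$x^{-\binom{k+1}2}\sum_{|A|=k}\prod_{a\in A}t_a$. It also lowers $\chi(L)$ by
$\binom{k+1}2$, lowers $K^2$ by $1$ and raises $LK$ by $k$. So the same
factor equals $(q/x)^{\binom{k+1}2}B_2^k/B_1$. The sets $A$ correspond to
partitions with at most $k$ parts, and $t_{a+1}/t_a\to q$. Hence the sum over
$A$ is $t_1\cdots t_k\,(\phi^{-1}+o(1))$, and
\[
q^{-\binom{k+1}2}\,t_1\cdots t_k=\phi\,B_2^k/B_1+o(1).
\]
Now apply $D\log$.
\end{proof}

Write $'$ for $t\frac{d}{dt}$, and let
$\wp(t)=t/(1-t)^2=\sum_wwt^w$, so that $\wp(1/t)=\wp(t)$. Equation
\eqref{eq:u} for gap $0$ says that $\sum_at_a=x$. Subtracting the equations
for gaps $a-1$ and $a$ leaves only the elevators with an end on floor $a$:
\begin{equation}\label{eq:locus}
t_a+\sum_{c\ge1,\ c\ne a}\wp'(t_a/t_c)=0\qquad(a\ge1).
\end{equation}
We encode these equations in the functions
\[
U=t+\sum_{c\ge1}\wp(t/t_c),\qquad X=\sum_{c\ge1}\frac{v_c}{1-t/t_c},\qquad
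Y=X'=\sum_{c\ge1}v_c\,\wp(t/t_c).
\]
Over the completed algebraic closure of $\QQ((q))$, these are meromorphic
functions of $t$ on $\PP^1\setminus\{0\}$. They and their derivatives are
bounded by $1$ on the circles $|t|=|q|^{a+1/2}$, $a\ge0$. The same is true
with any elements of $\QQ[[q]]$ in place of the $v_c$. So Liouville's theorem
applies: a polynomial in such functions with no pole at the $t_a$ or at
$\infty$ is entire in $1/t$, and is constant by Cauchy's estimates.

\begin{lemma}\label{lem:ode}
There is a $\lambda\in\QQ[[q]]$ such that
\[
4(Dx)\,X=YY''-\tfrac12Y'^2-(4U+\lambda)Y^2 .
\]
\end{lemma}

\begin{proof}
Let $\Phi=YY''-\frac12Y'^2-4UY^2$ and $R=Y'''-8UY'-4U'Y$, so that $\Phi'=YR$.
At $t=t_a\ee^s$ expand $U=s^{-2}+\sum_{i\ge0}U_is^i$ and
$Y=v_as^{-2}+\sum_{i\ge0}Y_is^i$. Then
\[
R=8(2v_aU_0+Y_0)\,s^{-3}+12v_aU_1\,s^{-2}+8(v_aU_2-Y_2)\,s^{-1}+O(1).
\]
The left side of \eqref{eq:locus} is $U_1$, and applying $D$ to it gives
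$2(v_aU_2-Y_2)$. So only the pole of order three survives. Put
$\lambda_a=-2(2v_aU_0+Y_0)/v_a\in\QQ[[q]]$ and
$\tilde Y=\sum_c\lambda_cv_c\,\wp(t/t_c)$. Then $R-2\tilde Y'$ has no pole at
any $t_a$. At infinity, $U=t+O(t^{-1})$ and $Y=(Dx)/t+O(t^{-2})$, because
$\sum_ct_c=x$. Liouville's theorem gives
\[
R=2\tilde Y'+4Dx .
\]

We claim that $\lambda_a$ does not depend on $a$. Neither $YR=\Phi'$ nor $Y$
has a residue at $s=0$, so $Y\tilde Y'$ has none. This says that
$\sum_{c\ne a}v_av_c(\lambda_c-\lambda_a)\wp''(t_c/t_a)=0$. The summand is
antisymmetric in $a$ and $c$, so summing over $a\le j$ gives
\[
\sum_{a\le j<c}v_av_c(\lambda_c-\lambda_a)\,\wp''(t_c/t_a)=0 .
\]
Here $v_av_c\,\wp''(t_c/t_a)$ has order exactly $c-a$ in $q$. If the claim
fails, choose $j$ such that $\lambda_{j+1}-\lambda_j$ has least order. Then
the term $(a,c)=(j,j+1)$ has smaller order than all the others, which is
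impossible.

Thus $\tilde Y=\lambda Y$, and $\Phi-\lambda Y^2-4(Dx)X$ has derivative zero.
It therefore has no poles, and it vanishes at infinity, so it is zero.
\end{proof}

\begin{proof}[Proof of \eqref{eq:B1}]
Put $t=t_a\ee^s$ in Lemma~\ref{lem:ode}, take the coefficient of $s^0$, and
let $a\to\infty$. For fixed $i$ we have $t_{a+i}/t_a\to q^i$ and
$v_{a+i}-v_a\to i$, and the terms of $U$ and $Y$ with index $a+i$ are
$O(q^{|i|})$. So, coefficientwise in $s$, we have $U=P+o(1)$ and
$Y=v_aP+V+o(1)$, where
\[
P=\sum_{i\in\ZZ}\wp(q^{-i}\ee^s)=s^{-2}+\cdots,\qquad
V=\sum_{i\in\ZZ}i\,\wp(q^{-i}\ee^s)=-2xs+\cdots .
\]
The series $P$ is even in $s$ and $V$ is odd, so the terms linear in $v_a$
do not contribute. The right side of Lemma~\ref{lem:ode} therefore gives
$\alpha v_a^2-18x^2+o(1)$, with $\alpha$ independent of $a$. On the left,
Lemma~\ref{lem:corner} gives
\begin{align*}
[s^0]X&=\sum_{c\le a}v_c-\frac{v_a}2-\sum_{i\ge1}\frac{2i\,q^i}{1-q^i}+o(1)\\
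&=\tfrac12v_a^2-\tfrac12b_2(b_2+1)-b_1-3g+o(1).
\end{align*}
Since $v_a=a+b_2+o(1)$, a second difference in $a$ shows that $\alpha=2Dx$.
What remains is $4Dx\,\big(b_1+\frac12b_2(b_2+1)+3g\big)=18x^2$, that is,
\[
8b_1+(2b_2+1)^2=1-24g+36x^2/Dx .
\]
The right side equals $D^2x/Dx$ by Chazy's equation
$D^3E=E\,D^2E-\frac32(DE)^2$ for the Eisenstein series $E=1-24g$; see
\cite[Section 5]{Za}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:Q}]
For the plane, $\chi(L)=\binom{d+2}2$, $K^2=9$ and $LK=-3d$. Put
\[
h=9b_1+12g+\tfrac12-\tfrac12D^2x/Dx .
\]
Applying $D\log$ to \eqref{eq:GYZ} gives
\[
\sum_{j\ge1}j\,Q_j(d)\,x^{j-1}Dx=\binom{d+2}2\Big(\frac{Dx}x-1\Big)-3d\,b_2+h .
\]
Now $[q^0]\,x^{i-1}Dx$ is the residue of $x^{i-1}dx$, which is $1$ for $i=0$
and $0$ otherwise. Hence
\begin{equation}\label{eq:Qh}
\delta\,Q_\delta(d)=[q^0]\;x^{-\delta}\Big(h-3d\,b_2-\binom{d+2}2\Big).
\end{equation}
Eliminating $b_1$ by \eqref{eq:B1} gives \eqref{eq:Q}. This completes the
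proof of Theorem~\ref{thm:closed}.
\end{proof}

\subsection*{Expansion to Order 14}

\begin{proof}[Proof of Theorem~\ref{thm:table}]
Expand \eqref{eq:B2} and \eqref{eq:B1} modulo $q^{15}$. The resulting
coefficients of $b_2$ and $h$ are listed in Appendix~\ref{app:series},
together with the intermediate series. Substituting them in \eqref{eq:Qh}
gives the table.
\end{proof}

\begin{example}
We have $h-3d\,b_2=-(15d+3)q+(63d-27)q^2+\cdots$ and
$x^{-2}=q^{-2}-12q^{-1}+84+\cdots$. Therefore
\[
2Q_2(d)=(63d-27)+12(15d+3)-84\binom{d+2}2=-42d^2+117d-75 .
\]
\end{example}

\section{The Polynomiality Threshold}\label{sec:threshold}

Define the \emph{reach} of an elevator by $r(e)=\max I$ if $w=1$, and
$r(e)=\max I+1$ if $w\ge2$. Let $r(G)$ be the largest reach of a member of
$G$. For plane curves, gap $0$ has width $0$ and is never covered. The
elevators available in degree $d$ are thus those with $\min I\ge1$ and
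$r(e)\le d$.

\begin{lemma}\label{lem:reach}
If $G$ is connected and covers $j$, then
\[
r(G)-j\le\delta(G)\qquad\text{and}\qquad r(G)-j+\kappa_j(G)\le\delta(G)+1 .
\]
\end{lemma}

\begin{proof}
For a single elevator the first inequality is clear. The second follows from
$\delta(e)\ge\kappa_j(e)+\sum_{i>j}\kappa_i(e)$, because $\kappa_i(e)\ge1$ for
all $i\in I$, except at the marked gap when $w=1$.

In general, take a shortest chain $e_0,\dots,e_k$ in $G$, with consecutive
members sharing a gap, from an elevator covering $j$ to one of largest reach.
For $i\ge1$ the elevator $e_i$ does not cover $j$, and the first inequality
at the shared gap gives $r(e_i)-r(e_{i-1})\le\delta(e_i)$. Add these bounds
to the inequalities for $e_0$, and use $\kappa_j(e)\le\delta(e)$ for the
members of $G$ outside the chain.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
Let $Q^{d,\delta}=[x^\delta]\log Z_{(0,1,\dots,d)}$. For a multiset $G$ of
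available long elevators, let $\gamma(G)=[y^G]\log Z_{(0,1,\dots,d)}$. To
compute $\gamma(G)$ we may set $y_e=0$ for $e\notin G$ in \eqref{eq:Z}.
Uncovered gaps then contribute a factor $1$, so $\gamma(G)$ does not depend
on $d$. If $G$ is disconnected, then \eqref{eq:Z} is a product of two series
in disjoint sets of variables, so $\gamma(G)=0$. Hence
\[
Q^{d+1,\delta}-Q^{d,\delta}=\sum_G\gamma(G)\prod_{e\in G}w(e)^2,
\]
where $G$ is connected, has cogenus $\delta$ and reach $d+1$, and covers only
gaps $j\ge1$.

Up to translation there are finitely many connected $G$ of cogenus $\delta$,
and each has exactly one translate of reach $d+1$. Let $d\ge\delta$. By
Lemma~\ref{lem:reach}, every gap $j$ covered by this translate satisfies
$j\ge1$ and $\kappa_j(G)\le j$. So the translate occurs in the sum, and
Lemma~\ref{lem:inversion} gives
\[
\gamma(G)=-\sum_j j\,[y^G]\log\zeta_j-[y^G]\log\det M .
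\]
Translating $G$ merely shifts the indices of $\zeta$ and $M$, so this is an
affine function of $d$. Therefore $Q^{d,\delta}$ is a polynomial of degree at
most $2$ for $d\ge\delta$. By Theorem~\ref{thm:floor}(1), $N^{d,\delta}$ is a
polynomial in $Q^{d,1},\dots,Q^{d,\delta}$, and the theorem follows.
\end{proof}

\section{Leading Coefficients}\label{sec:coeffs}

The passage from the first few $Q_j$ to the leading coefficients of every
$N_\delta$ is due to Kleiman and Piene \cite{KP} and N.~Qviller \cite{Qv}. We
include the argument.

\begin{proof}[Proof of Theorem~\ref{thm:coeffs}]
Splitting off $\exp(Q_1x)$ from the generating function gives
\[
N_\delta(d)=\sum_{k=0}^\delta\frac{\big(3(d-1)^2\big)^{\delta-k}}{(\delta-k)!}\,\Pi_k(d).
\]
Each monomial of $\Pi_k$ is a product of at most $\lfloor k/2\rfloor$ of the
polynomials $Q_j$, all of degree at most $2$. The $k$th summand thus has
degree at most $2\delta-2\lceil k/2\rceil$, which is at most $2\delta-10$ for
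$k\ge9$.
\end{proof}

\appendix
\section{Series Coefficients up to Order 14}\label{app:series}

Formula \eqref{eq:B2} can be expanded as it stands. The following shortcut
keeps the arithmetic within reach of a hand calculation. By Jacobi's triple
product,
\[
\vartheta=\sum_{n\ge0}(-1)^nq^{\binom{n+1}2}(\xi^{-n}+\dots+\xi^n)
=\phi\prod_{n\ge1}(1-q^n\xi)(1-q^n\xi^{-1}).
\]
Write $\vartheta S=\sum_iT_i\xi^i$. Splitting its logarithm into constant,
positive and negative powers of $\xi$ gives
\[
\vartheta S=C\,W(\xi)\,W(\xi^{-1}),\qquad C=\phi B_2^2,\qquad
W=1+\sum_{i\ge1}W_i\xi^i .
\]
Multiplying out $\vartheta S$ modulo $q^{15}$, one finds the values of
$T_0,T_1,T_2$ below, and that $T_i=O(q^{i(i+3)/2})$ for $i\ge0$ to this
precision. The $W_i$ satisfy the same bounds, because
$CW(\xi)=\vartheta S/W(\xi^{-1})$. Hence
\begin{align*}
T_0&\equiv C(1+W_1^2+W_2^2)\pmod{q^{15}},\\
T_1&\equiv CW_1(1+W_2)\pmod{q^{13}},\\
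T_2&\equiv CW_2\pmod{q^{11}}.
\end{align*}
These congruences determine $C$ modulo $q^{15}$, one coefficient at a time.
Then $b_2=\frac12(D\log C+g)$, and \eqref{eq:B1} gives $b_1$ and so $h$.

The table lists the coefficients of $q^n$. The constant terms are $1$ for
$T_0$ and $C$, and $0$ for the other series. Blank entries are not needed.
{\footnotesize
\[
\begin{array}{r|r|r|r|r|r|r}
n&T_0&T_1&T_2&C&b_2&h\\ \hline
1&9&0&0&9&5&-3\\
2&18&-9&0&18&-21&-27\\
3&51&-21&0&51&200&573\\
4&36&-81&0&-45&-1693&-7887\\
5&198&-54&36&549&14430&92367\\
6&63&-246&39&-3537&-123492&-995409\\
7&450&-135&135&26289&1067512&10259022\\
8&333&-360&234&-202221&-9312189&-102990663\\
9&617&-489&189&1586687&81815537&1016604600\\
10&477&-729&459&-12662334&-722848446&-9918419787\\
11&1755&-315&&102436623&6415466568&95955671655\\
12&90&-1800&&-838328562&-57154784116&-922481653017\\
13&1818&&&6928203492&510823463974&8825399522157\\
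14&2511&&&-57739045644&-4578101470824&-84109838091390
\end{array}
\]}

\end{document}
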